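\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Annihilating Coulomb particles]{Propagation of chaos for annihilating Coulomb particles and Langevin's recombination law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ Brownian particles in $\R^d$, $d\geq2$, interacting through the Coulomb force without cutoff. Some pairs attract each other, and particles are removed when they collide. We prove that the system is well posed and that propagation of chaos holds on every finite time interval, with no smallness assumption. A positive fraction of the particles collide, and the limit is a drift-diffusion system with a quadratic recombination term. The coefficient of this term is the one predicted by Langevin in 1903.
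\end{abstract}
\maketitle

\section{Introduction and main results}

We derive the equations for a diffusing and recombining gas of ions from a stochastic system of point charges. The microscopic model has no cutoff, no reaction radius and no reaction rate: two particles react only if they reach the same point.

\subsection{The drift-diffusion system with recombination}
Let $d\geq2$, let $G$ be the fundamental solution of $-\Delta$ in $\R^d$, and set
\[
K(x):=-\nabla G(x)=\frac{x}{|\mathbb S^{d-1}|\,|x|^d},\qquad\text{so that}\quad \dv K=\delta_0 .
\]
Let $\Sigma$ be a finite set of species. We fix diffusion coefficients $D_\alpha>0$, mobilities $m_\alpha>0$ and a real symmetric matrix $(c_{\alpha\beta})_{\alpha,\beta\in\Sigma}$, and we put
\begin{equation}\label{eq:coef}
a_{\alpha\beta}:=m_\alpha c_{\alpha\beta},\qquad \kappa_{\alpha\beta}:=(m_\alpha+m_\beta)\max(-c_{\alpha\beta},0).
\end{equation}
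Species $\alpha$ and $\beta$ attract each other exactly when $\kappa_{\alpha\beta}>0$. The limit equation is
\begin{equation}\label{eq:PDE}
\partial_t\rho^\alpha+\dv(\rho^\alpha E^\alpha)=D_\alpha\Delta\rho^\alpha-\rho^\alpha\sum_{\beta}\kappa_{\alpha\beta}\rho^\beta,
\qquad E^\alpha:=\sum_\beta a_{\alpha\beta}K*\rho^\beta .
\end{equation}

The main example is $\Sigma=\{+1,-1\}$ with $c_{\alpha\beta}=\alpha\beta$. With $E=K*(\rho^+-\rho^-)$, the system reads
\begin{equation}\label{eq:ions}
\partial_t\rho^\pm\pm m_\pm\dv(\rho^\pm E)=D_\pm\Delta\rho^\pm-(m_++m_-)\rho^+\rho^- .
\end{equation}
This is the bipolar drift-diffusion (Poisson--Nernst--Planck) system with Langevin recombination, a classical model for dense ionized gases and organic semiconductors. The coefficient $m_++m_-$ was proposed by Langevin \cite{Lan}. The two-body computations of Onsager \cite{Ons} and Debye \cite{Deb} explain why it does not depend on $D_\pm$.

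A second example is a single species with $D=m=1$ and $c=-\chi<0$. We then get the Keller--Segel equation with a sink,
\begin{equation}\label{eq:KS}
\partial_t\rho=\Delta\rho+\chi\dv(\rho\,K*\rho)-2\chi\rho^2 .
\end{equation}

\subsection{The particle system}
Particle $i\in\{1,\dots,N\}$ has a species $\alpha_i$, a position $X^i_t$ and a removal time $T_i\in(0,\infty]$. We set $Z^i_t=(X^i_t,\alpha_i)\in\X:=\R^d\times\Sigma$ and abbreviate $D_i=D_{\alpha_i}$, $a_{ij}=a_{\alpha_i\alpha_j}$, $\kappa_{ij}=\kappa_{\alpha_i\alpha_j}$. For $t<T_i$,
\begin{equation}\label{eq:part}
dX^i_t=b^i_t\,dt+\sqrt{2D_i}\,dB^i_t,\qquad b^i_t:=\frac1N\sum_{j\neq i}\one_{\{t<T_j\}}a_{ij}K(X^i_t-X^j_t).
\end{equation}
The $B^i$ are independent $d$-dimensional Brownian motions, independent of the initial data.

The process is built as follows. As long as the positions are distinct, the coefficients are locally Lipschitz, so there is a unique strong solution up to a maximal time $\zeta$. Suppose that $\zeta<\infty$.
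\begin{itemize}
\item If all positions have limits as $t\uparrow\zeta$, some of these limits coincide. Particles with the same limit are said to \emph{collide}. They are removed, $X^i_{T_i}$ denotes their limit position, and the other particles continue.
\item If some position has no limit, we say that the construction \emph{fails} and we remove all the particles. We will show that this has probability zero.
\end{itemize}
There are finitely many such steps. We describe the surviving particles and the collisions by
\[
\mu^N_t:=\frac1N\sum_{i}\one_{\{t<T_i\}}\delta_{Z^i_t},\qquad
\nu^N:=\frac1N\sum_{i\neq j}\one_{\{i\text{ and }j\text{ collide}\}}\delta_{(T_i,X^i_{T_i},\alpha_i,\alpha_j)} .
\]

\subsection{Weak solutions}
Throughout the paper we use the conjugate exponents
\[
q:=2d,\qquad p:=\frac{2d}{2d-1}<\frac d{d-1}.
\]
We equip $\X$ with the product of the Lebesgue and counting measures, and we identify measures with their densities. Let $\mathbf M$ be the set of nonnegative measures on $\X$ of mass at most one. It carries the bounded Lipschitz distance $d_{BL}$, which metrizes weak convergence.

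\begin{defi}
A weak solution of \eqref{eq:PDE} on $[0,T]$ is a path $\rho\in C([0,T],\mathbf M)$ such that $\sup_{t\leq T}\|\rho_t\|_q<\infty$ and
\[
\langle\rho_t,\varphi\rangle=\langle\rho_0,\varphi\rangle+\int_0^t\mathcal G(\rho_s,\varphi)\,ds
\]
for all $t\leq T$ and $\varphi\in C^2_c(\X)$, where
\[
\mathcal G(\rho,\varphi):=\sum_\alpha\int_{\R^d}\rho^\alpha\Big(D_\alpha\Delta\varphi^\alpha+E^\alpha\cdot\nabla\varphi^\alpha-\varphi^\alpha\sum_\beta\kappa_{\alpha\beta}\rho^\beta\Big)dx .
\]
\end{defi}

\subsection{Notation and propagation of chaos}
For $\mu\in\mathbf M$ we write $\bar\mu=\sum_\alpha\mu^\alpha$, a measure on $\R^d$. For a set $I$ of labels we write $T_I=\min_{i\in I}T_i$.

Let $F^N_0$ be the law of $(Z^1_0,\dots,Z^N_0)$ and $F^N_{0,k}$ its marginal on $\X^k$. We assume that $F_0^N$ is symmetric and that, for some constant $A_0$,
\begin{equation}\label{eq:H1}
F^N_{0,k}(z_1,\dots,z_k)\leq\prod_{i=1}^k\frac{A_0}{(1+|x_i|)^{d+1}},\qquad 1\leq k\leq N .
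\end{equation}
For the limit theorem we also assume that $A_0$ does not depend on $N$ and that the initial data are $\rho_0$-chaotic in the sense of \cite{Szn}, that is,
\begin{equation}\label{eq:H2}
d_{BL}(\mu^N_0,\rho_0)\to0\quad\text{in probability}.
\end{equation}
Then $\rho_0$ is a bounded probability density on $\X$. Both assumptions hold for independent initial data with density $\rho_0\leq A_0(1+|x|)^{-d-1}$.

\subsection{Main results}
We begin with the limit equation.

\begin{theo}\label{th:PDE}
Let $\rho_0$ be a bounded probability density on $\X$. For every $T>0$, equation \eqref{eq:PDE} has exactly one weak solution on $[0,T]$ starting from $\rho_0$. It satisfies $\|\rho_t\|_\infty\leq\|\rho_0\|_\infty$.
\end{theo}

The second result describes the collisions for fixed $N$.

\begin{theo}\label{th:part}
Let $N\geq2$ and assume \eqref{eq:H1}. Almost surely, the construction of \eqref{eq:part} never fails, no three particles collide at the same point, and $\kappa_{ij}>0$ whenever $i$ and $j$ collide.
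\end{theo}

Our main result is the following.

\begin{theo}\label{th:chaos}
Assume \eqref{eq:H1} and \eqref{eq:H2}. Let $\rho$ be the solution given by Theorem \ref{th:PDE}, and let $T>0$. As $N\to\infty$:

(i) $\sup_{t\leq T}d_{BL}(\mu^N_t,\rho_t)\to0$ in probability.

(ii) The restriction of $\nu^N$ to $[0,T]\times\R^d\times\Sigma^2$ converges weakly, in probability, to the measure $\kappa_{\alpha\beta}\,\rho^\alpha_t(x)\rho^\beta_t(x)\,dt\,dx$.

(iii) For all $k\geq1$ and $t>0$, the law of $(Z^1_t,\dots,Z^k_t)$, restricted to the event that these $k$ particles are still present, converges to $\rho_t^{\otimes k}$ in total variation.
\end{theo}

Point (ii) is Langevin's law. In the case \eqref{eq:KS}, it says that a fraction $2\chi\int_0^t\|\rho_s\|_2^2ds$ of the particles has collided by time $t$. This fraction is positive for every $\chi>0$ and $t>0$.

\subsection{Comments}
Our starting point is the work of Godinho and Qui\~ninao \cite{GQ} on a sub-critical Keller--Segel model in the plane, which builds on Fournier, Hauray and Mischler \cite{FHM}. Their key idea is that the Fisher information dissipated by the noise in the $N$-particle equation absorbs the singular attraction, uniformly in $N$. Collisions are then controlled by applying It\^o's formula to a singular function of the distances, as in \cite{Tak}, and the limit is obtained from tightness and uniqueness.

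In their entropy inequality, the term to be absorbed is the divergence of the kernel. For the Coulomb kernel this is a Dirac mass, and it cannot be absorbed. However, if colliding particles are removed, the density of the survivors does not see the Dirac mass, which becomes an outgoing flux. The dissipation is then free to control the remaining terms. The flux is what produces the recombination term.

For Brownian particles with \emph{repulsive} Coulomb forces, mean-field limits are known; see \cite{LLY,LL} for dimension three. With attraction, the results without cutoff that we know of concern the plane: \cite{FJ,BJW,Tar} for the Keller--Segel model and \cite{MPS} for charges of both signs. There the particles are not removed and the limit has no sink. In dimension $d\geq3$, attractive Coulomb forces have been treated after regularization, for instance in \cite{ORT}. The regularization is at a scale much larger than the length $N^{-1/(d-2)}$ at which pairs are captured, so collisions play no role. For annihilating charges, a continuum limit was obtained in \cite{MPP} for deterministic particles on the line. Reaction terms were derived from Brownian particles in \cite{LN,Szn87,HR}, for models with a prescribed reaction radius and no long-range force.

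To our knowledge, Theorem \ref{th:chaos} is the first mean-field limit for annihilating Coulomb charges in dimension $d\geq2$. It also appears to be the first one for overdamped Brownian particles with an attractive Coulomb force and no cutoff in dimension $d\geq3$.

Two further ideas are borrowed. First, we replace the entropy by the $L^q$ norms of the marginals, and the Fisher information by $\int F^{q-2}|\nabla F|^2$. This comes from Bresch, Jabin and Soler \cite{BJS}; see also \cite{Lac}. Their estimate holds for short times and, for first order systems, requires the negative part of the divergence of the force to be bounded. To reach all times, we stop the system when its density at a fixed small scale $\eps$ becomes large. Until then, consecutive marginals are coupled only through a coefficient of order $\eps$. Second, we count collisions by applying It\^o's formula to the solution of a two-body problem, as Hammond and Rezakhanlou do in \cite{HR}. Here this solution is explicit: it is a truncation of the capture probability computed by Onsager \cite{Ons}.

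We do not obtain a rate of convergence. We also do not treat vanishing noise, or models in which colliding particles merge and keep interacting.

\subsection{Plan of the paper}
Section 2 collects estimates on the kernel and introduces the norm used for the marginals. Section 3 contains the a priori bounds and the proof of Theorem \ref{th:part}. In Section 4 we compute the collision rate, prove tightness and identify the limit points. Theorem \ref{th:PDE} and Theorem \ref{th:chaos} (i)--(ii) are proved in Section 5, and the convergence in total variation in Section 6.

\section{Preliminaries}

We first split the kernel into a short-range part and a bounded part. Fix a smooth radial probability density $\eta$ supported in the unit ball. For $r\in(0,1]$, let
\[
\eta_r:=r^{-d}\eta(\cdot/r),\qquad g_r:=G-G*\eta_r,\qquad K_r:=-\nabla g_r=K-K*\eta_r .
\]
We write $\one_r$ for the indicator function of $\{|x|<r\}$, and $K^\flat:=|K|\one_1$. Note that $K^\flat\in L^p$ and $|K|\leq K^\flat+C$.

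\begin{lemma}\label{lem:kernel}
(i) Outside the origin, $g_r$ is smooth and $\Delta g_r=-\dv K_r=\eta_r$. Moreover $g_r(x)\to+\infty$ as $x\to0$, and
\[
|K_r|\leq|K|\one_r,\qquad0\leq g_r\leq r|K|\one_r,\qquad|K*\eta_r|\leq Cr^{1-d}.
\]
(ii) We have
\[
\||K|\one_r\|_p\leq Cr^{1/2},\quad\|g_r\|_p\leq Cr^{3/2},\quad\|\eta_r\|_p\leq Cr^{-1/2},\quad\|\one_r\|_p\leq Cr^{d-1/2}.
\]
(iii) For $s\in\{q,\infty\}$, $\||K|*f\|_\infty\leq C(\|f\|_1+\|f\|_s)$.
\end{lemma}

\textbf{Proof.} By Newton's theorem, $K*\eta_r(x)=K(x)\int_{|y|<|x|}\eta_r(y)dy$, and $g_r=0$ on $\{|x|\geq r\}$. This gives the bounds on $K_r$ and $K*\eta_r$. The bounds on $g_r$ follow by integrating $K_r$ along a ray. Point (ii) follows by scaling, since $d/p=d-1/2$. Point (iii) follows from $|K|\leq K^\flat+C$ and H\"older's inequality. \hfill$\square$
\medskip

We need to integrate functions of the relative positions only, and these do not decay when all the particles are translated together. Let therefore $\Omega_k$ be the quotient of $\X^k$ by the simultaneous translations of the $k$ positions by a vector of $\Z^d$. We identify $\Omega_k$ with the domain $\{x_1\in[0,1)^d\}$, and functions on $\Omega_k$ with invariant functions on $\X^k$. For a finite measure $F\geq0$ on $\X^k$, let $\tilde F$ be its image on $\Omega_k$, and set
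\[
[F]:=\|\tilde F\|_{L^q(\Omega_k)},
\]
with $[F]=\infty$ if $\tilde F$ has no density.

\begin{lemma}\label{lem:norm}
(i) $\|F\|_{L^q(\X^k)}\leq[F]$.

(ii) Consider a tree with vertices $1,\dots,k$ and a function $f_e\geq0$ on $\R^d$ for each edge $e=(i,j)$. Then
\[
\int\prod_{e=(i,j)}f_e(x_i-x_j)\,dF\leq|\Sigma|^k\,[F]\prod_e\|f_e\|_p .
\]
(iii) Under \eqref{eq:H1}, there is $A_1\geq1$, depending only on $A_0$ and $d$, such that $[F^N_{0,k}]\leq A_1^k$ for all $k\leq N$.
\end{lemma}

\textbf{Proof.} The density of $\tilde F$ is the sum of the translates of the density of $F$. Hence (i) follows from $\sum_n t_n^q\leq(\sum_nt_n)^q$ for $t_n\geq0$. For (ii), apply H\"older's inequality on $\Omega_k$, and take $x_1\in[0,1)^d$ and the differences along the edges as variables. For (iii), note that $\tilde F^N_{0,k}$ is a probability density bounded by $A_0^k\sup_x\sum_{n\in\Z^d}(1+|x+n|)^{-d-1}$. \hfill$\square$

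\section{Well-posedness of the particle system}

In this section we assume \eqref{eq:H1}. By pathwise uniqueness, the particles are exchangeable. Given $\eps\in(0,1]$ and $M\geq1$, we introduce the stopping time
\begin{equation}\label{eq:tau}
\tau:=\inf\{t\geq0:\ \|\eta_\eps*\bar\mu^N_t\|_\infty\geq M\}.
\end{equation}
By right continuity, $\|\eta_\eps*\bar\mu^N_\tau\|_\infty\geq M$ when $\tau<\infty$. For $k\leq N$, let $F_k(t)$ be the law of $(Z^1_t,\dots,Z^k_t)$ restricted to $\{t<T_{\{1,\dots,k\}}\wedge\tau\}$. We set $y_k(t):=[F_k(t)]$ and $y_{N+1}:=0$. The following estimate is the core of the paper.

\begin{prop}\label{prop:Lq}
There is $C_0\geq1$, depending only on $d$, $\Sigma$ and the coefficients, such that the following holds with $\Lambda:=C_0M^2$.

(i) For every $k\leq N$, the function $y_k$ is locally bounded, and
\begin{equation}\label{eq:hier}
y_k(t)^2\leq e^{\Lambda kt}A_1^{2k}+C_0k\eps\int_0^te^{\Lambda k(t-s)}y_{k+1}(s)^2ds .
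\end{equation}
(ii) Let $T>0$ and $A:=A_1e^{\Lambda T}$. If $\eps\leq A^{-2}$, then $y_k(t)\leq A^k$ for all $k\leq N$ and $t\leq T$.
\end{prop}

\textbf{Proof.} We prove (i) by downward induction on $k$, so we assume that $y_{k+1}$ is locally bounded. In this proof, $C$ depends only on $d$, $\Sigma$ and the coefficients.

Fix $\delta>0$. Let $\theta$ be the minimum of $T_{\{1,\dots,k\}}$, of $\tau$, and of the first time at which two of the first $k$ particles are at distance at most $\delta$. Let $\mathbf Z_t$ be the image of $(Z^1_t,\dots,Z^k_t)$ in $\Omega_k$, and let $\Phi_t$ be its law restricted to $\{t<\theta\}$. Then $\Phi_t$ increases to $\tilde F_k(t)$ as $\delta\downarrow0$. It thus suffices to bound $\|\Phi_t\|_q^2$ by the right-hand side of \eqref{eq:hier}.

\textit{Step 1. Splitting the drift.} For $i\leq k$ and $t<\theta$, we write $b^i_t=V_i(\mathbf Z_t)+\ell^i_t+n^i_t$, where
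\begin{align*}
V_i(z)&:=\frac1N\sum_{j\leq k,\,j\neq i}a_{ij}K_\eps(x_i-x_j),\\
\ell^i_t&:=\frac1N\sum_{j\neq i}\one_{\{t<T_j\}}a_{ij}(K*\eta_\eps)(X^i_t-X^j_t),\\
n^i_t&:=\frac1N\sum_{j>k}\one_{\{t<T_j\}}a_{ij}K_\eps(X^i_t-X^j_t).
\end{align*}
We examine the three terms in turn.

In the definition of $V=(V_1,\dots,V_k)$ we may replace $K_\eps$ by a smooth field which agrees with it on $\{|x|\geq\delta/2\}$. Then $V$ is smooth, with bounded derivatives. On the support of $\Phi_t$, the mutual distances are at least $\delta$. Moreover, since $\theta\leq\tau$, we have there $N^{-1}\sum_{j\leq k}\eta_\eps(x_i-x_j)\leq M$ for each $i$. Hence
\begin{equation}\label{eq:div}
|\dv V|=\Big|\frac1N\sum_{i\neq j}a_{ij}\eta_\eps(x_i-x_j)\Big|\leq CkM\quad\text{on the support of }\Phi_t .
\end{equation}

By Lemma \ref{lem:kernel} (iii), for $t<\tau$ we have $|\ell^i_t|\leq C\||K|*\eta_\eps*\bar\mu^N_t\|_\infty\leq CM$.

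Finally, let $J^i_t$ be the vector measure on $\Omega_k$ defined by
\[
\int\varphi\,dJ^i_t=\E[\one_{\{t<\theta\}}\varphi(\mathbf Z_t)(\ell^i_t+n^i_t)].
\]
By exchangeability, $|J^i_t|\leq CM\Phi_t+H^i_t$, where
\[
H^i_t(z):=C\int_\X|K_\eps(x_i-x')|\,\tilde F_{k+1}(t,z,z')\,dz'
\]
(and $H^i_t=0$ if $k=N$). The same majorant holds if $\ell^i_t+n^i_t$ is replaced by its norm in the definition of $J^i_t$. H\"older's inequality in $z'$ and Lemma \ref{lem:kernel} give
\begin{equation}\label{eq:H}
\|H^i_t\|_{L^q(\Omega_k)}\leq C\eps^{1/2}y_{k+1}(t).
\end{equation}

\textit{Step 2. A differential inequality.} Let $\varphi\geq0$ be smooth and compactly supported on $\Omega_k$, and apply It\^o's formula to $\varphi(\mathbf Z_t)$ on $[0,\theta)$. By Step 1, the drift term is integrable and the martingale has a bounded integrand. So $\varphi(\mathbf Z_t)$ has a limit at $\theta$ when $\theta<\infty$, and this limit is nonnegative. Discarding it, we obtain for $s\leq t$
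\begin{align}\label{eq:sub}
\int\varphi\,d\Phi_t-\int\varphi\,d\Phi_s\leq\int_s^t\Big[&\int\Big(\sum_iD_i\Delta_i\varphi+V\cdot\nabla\varphi\Big)d\Phi_u+\sum_i\int\nabla_i\varphi\cdot dJ^i_u\Big]du .
\end{align}

Let $\omega$ be a smooth probability density on $(\R^d)^k$ supported in the ball of radius $h$ around the origin. Set
\[
f_t:=\Phi_t*\omega,\qquad j^i_t:=J^i_t*\omega+(V_i\Phi_t)*\omega-V_if_t .
\]
Since $V$ is Lipschitz, the commutator in $j^i_t$ is bounded by $h\,\mathrm{Lip}(V)f_t$. Thus, for $h$ small enough independently of $t$,
\begin{equation}\label{eq:j}
|j^i_t|\leq CMf_t+H^i_t*\omega,
\end{equation}
and \eqref{eq:div} holds on the support of $f_t$ with a larger constant $C$. Taking for $\varphi$ the periodized translates of $\omega(-\,\cdot)$ in \eqref{eq:sub}, we get, at every point of $\Omega_k$,
\[
f_t-f_s\leq\int_s^tw_u\,du,\qquad w:=\sum_iD_i\Delta_if-\dv(Vf)-\sum_i\dv_ij^i .
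\]
In particular $t\mapsto f_t(z)$ has locally bounded variation. By convexity, $f_t^q-f_s^q\leq qf_t^{q-1}\int_s^tw_u\,du$. Summing over a partition whose mesh tends to zero, we find
\[
f_t^q\leq f_0^q+q\int_0^tf_u^{q-1}w_u\,du .
\]

\textit{Step 3. The dissipation absorbs the interaction.} For fixed $h$, the functions $f$, $j^i$ and their derivatives in space are bounded in $L^q(\Omega_k)$, locally uniformly in time. We may therefore integrate by parts:
\begin{align*}
\int f^{q-1}w={}&-(q-1)\sum_i\int D_if^{q-2}|\nabla_if|^2-\Big(1-\frac1q\Big)\int f^q\dv V\\
&+(q-1)\sum_i\int f^{q-2}\nabla_if\cdot j^i .
\end{align*}
By Young's inequality, the first and third terms together are at most $C\sum_i\int f^{q-2}|j^i|^2$. Using \eqref{eq:div}, \eqref{eq:H}, \eqref{eq:j} and H\"older's inequality, we deduce that $\|f_t\|_q^q\leq\Psi(t)$, where
\[
\Psi(t):=A_1^{kq}+Ck\int_0^t\big(M^2\|f_u\|_q^q+\eps\,y_{k+1}(u)^2\|f_u\|_q^{q-2}\big)du .
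\]
Consequently $(\Psi^{2/q})'\leq C_0k(M^2\Psi^{2/q}+\eps y_{k+1}^2)$ for a suitable $C_0\geq1$. By Gr\"onwall's lemma, $\|f_t\|_q^2$ is bounded by the right-hand side of \eqref{eq:hier}. Letting $h\to0$ and then $\delta\to0$ proves (i).

\textit{Step 4. Closing the hierarchy.} We show by downward induction that $y_k(t)\leq(A_1e^{\Lambda t})^k$ on $[0,T]$. This is trivial for $k=N+1$. If it holds for $k+1$, then
\[
C_0\eps\,y_{k+1}(s)^2\leq C_0\eps A^2A_1^{2k}e^{2\Lambda ks}\leq\Lambda A_1^{2k}e^{2\Lambda ks}.
\]
Inserting this in \eqref{eq:hier}, we obtain
\[
y_k(t)^2\leq A_1^{2k}\Big(e^{\Lambda kt}+\Lambda k\int_0^te^{\Lambda k(t+s)}ds\Big)=A_1^{2k}e^{2\Lambda kt}.
\]
This proves (ii). \hfill$\square$
\medskip

Fix $T>0$. We will use Proposition \ref{prop:Lq} in two settings.
\begin{itemize}
\item[(a)] $N$ is fixed, $\eps=1$ and $M>\max(1,\|\eta\|_\infty)$. Then $\tau=\infty$, and by (i) we have $y_k\leq A^k$ on $[0,T]$ for some $A\geq A_1$ which depends on $N$.
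\item[(b)] $M$ is given, and $A$ and $\eps=A^{-2}$ are as in (ii). They do not depend on $N$.
\end{itemize}
From now on, constants may also depend on $A$ and $T$. They do not otherwise depend on $N$, and they depend on $r$ only when this is indicated.

Write $Y^{ij}:=X^i-X^j$ and $\theta_I:=T_I\wedge\tau\wedge T$, abbreviated as $\theta_{ij}$ or $\theta_{ijl}$. By Lemma \ref{lem:norm} and exchangeability, for any tree on a set $I$ of at most four labels,
\begin{equation}\label{eq:tree}
\E\Big[\one_{\{t<\theta_I\}}\prod_{e=(i,j)}f_e(Y^{ij}_t)\Big]\leq C\prod_e\|f_e\|_p .
\end{equation}
At $t=0$, the same bound holds without the indicator function. In particular,
\begin{equation}\label{eq:drift}
\E[\one_{\{t<\theta_{\{i\}}\}}|b^i_t|]\leq C .
\end{equation}
In setting (a), this shows that $\int_0^{T_i\wedge T}|b^i_t|dt<\infty$ a.s.\ for all $i$ and $T$. The positions therefore have limits at all finite removal times, and \emph{the construction a.s.\ never fails}.

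We now study pairs. Let $r\in(0,1]$ and $D_{ij}:=D_i+D_j$. For $t<T_{\{i,j\}}$,
\begin{equation}\label{eq:Y}
dY^{ij}_t=\frac{a_{ij}+a_{ji}}NK_r(Y^{ij}_t)\,dt+R^{ij}_t\,dt+d\mathcal B^{ij}_t,
\end{equation}
where $\mathcal B^{ij}:=\sqrt{2D_i}B^i-\sqrt{2D_j}B^j$. The remainder $R^{ij}$ contains the bounded part $K*\eta_r$ of the force between $i$ and $j$, and the forces exerted by the other particles. Hence
\begin{equation}\label{eq:R}
|R^{ij}_t|\leq C\Big(1+\frac{r^{1-d}}N\Big)+\frac CN\sum_{l\neq i,j}\one_{\{t<T_l\}}\big(K^\flat(Y^{il}_t)+K^\flat(Y^{jl}_t)\big),
\end{equation}
and \eqref{eq:tree} gives
\begin{equation}\label{eq:KR}
\E\big[\one_{\{t<\theta_{ij}\}}|K_r(Y^{ij}_t)||R^{ij}_t|\big]\leq Cr^{1/2}\Big(1+\frac{r^{1-d}}N\Big).
\end{equation}

We introduce the truncated capture probability
\[
u_{ij}(y):=1-\exp\big(-\lambda_{ij}g_r(y)\big),\qquad\lambda_{ij}:=\frac{\kappa_{ij}}{ND_{ij}},\qquad U^{ij}_t:=u_{ij}(Y^{ij}_t).
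\]
If $\kappa_{ij}=0$, then $u_{ij}\equiv0$. If $\kappa_{ij}>0$, then $u_{ij}$ is continuous on $\R^d$ and $u_{ij}(0)=1$. In both cases,
\begin{equation}\label{eq:u}
0\leq u_{ij}\leq\min\Big(\one_r,\frac CNg_r\Big),\qquad|\nabla u_{ij}|\leq\frac CN|K_r| .
\end{equation}
Outside the origin we have
\[
\nabla u_{ij}=-\lambda_{ij}(1-u_{ij})K_r,\qquad\Delta u_{ij}=\lambda_{ij}(1-u_{ij})(\eta_r-\lambda_{ij}|K_r|^2).
\]
When $\kappa_{ij}>0$, we have $a_{ij}+a_{ji}=-\kappa_{ij}$. The terms in $|K_r|^2$ then cancel in It\^o's formula, and for $t<T_{\{i,j\}}$
\begin{equation}\label{eq:U}
dU^{ij}_t=\frac{\kappa_{ij}}N(1-U^{ij}_t)\,\eta_r(Y^{ij}_t)\,dt+\nabla u_{ij}(Y^{ij}_t)\cdot\big(R^{ij}_t\,dt+d\mathcal B^{ij}_t\big).
\end{equation}

\begin{lemma}\label{lem:pairs}
In both settings (a) and (b), the following holds for all $r\in(0,1]$.

(i) $\displaystyle\E\int_0^{\theta_{12}}|\nabla u_{12}(Y^{12}_t)|^2dt\leq\frac{C_r}N$. In particular, \eqref{eq:U} holds up to and including time $\theta_{ij}$, with a square integrable martingale.

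(ii) If $N\geq3$, then $\displaystyle\E\big[U^{12}_{\theta_{123}}U^{13}_{\theta_{123}}\big]\leq\frac{Cr^{1/2}}{N^2}$.
\end{lemma}

\textbf{Proof.} (i) Write $U=U^{12}$. The process $2U-U^2$ is nonnegative, and
\[
d(2U-U^2)=2(1-U)\,dU-2D_{12}|\nabla u_{12}(Y^{12})|^2dt .
\]
We stop it at $\theta_{12}$, or earlier if $|Y^{12}|\leq\delta$, take expectations and let $\delta\to0$. By \eqref{eq:u} and \eqref{eq:U}, the quantity to be estimated is at most
\[
\frac CN\,\E\Big[g_r(Y^{12}_0)+\int_0^{\theta_{12}}\big(\eta_r(Y^{12}_t)+|K_r(Y^{12}_t)||R^{12}_t|\big)dt\Big].
\]
We conclude with \eqref{eq:tree} and \eqref{eq:KR}.

(ii) By (i) and the bound $0\leq U^{ij}\leq1$, the martingale part of $U^{12}U^{13}$, stopped at $\theta_{123}$, has mean zero. The initial value has expectation at most $Cr^3/N^2$. The drift is bounded by a constant times
\[
\frac1{N^2}|K_r(Y^{12})||K_r(Y^{13})|+\frac1NU^{13}\eta_r(Y^{12})+\frac1NU^{13}|K_r(Y^{12})||R^{12}|,
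\]
plus the same expression with $2$ and $3$ exchanged. We estimate expectations on $\{t<\theta_{123}\}$ using \eqref{eq:tree} and Lemma \ref{lem:kernel}. The first term gives $Cr/N^2$. So does the second one, because $u_{13}\leq Cg_r/N$. In the third term we insert \eqref{eq:R} and treat its parts separately.
\begin{itemize}
\item For the constant and for the sum over $l\geq4$, we use $u_{13}\leq Cg_r/N$ and get $Cr^{1/2}r^{3/2}/N^2$.
\item For $r^{1-d}/N$, we use $u_{13}\leq\one_r$ and get $Cr^{1/2}r^{1-d}r^{d-1/2}/N^2=Cr/N^2$.
\item For $l=3$, we use $u_{13}\leq1$ and get $Cr^{1/2}\|K^\flat\|_p/N^2$.
\end{itemize}
Integrating in time proves (ii). \hfill$\square$
\medskip

\textbf{Proof of Theorem \ref{th:part}.} We have already seen that the construction does not fail. We work in setting (a), with $T$ arbitrary.

\textit{Step 1. Only attracting pairs collide.} On the event $\{\kappa_{12}=0\}$, which depends only on the initial data, we have $a_{12}+a_{21}\geq0$. By \eqref{eq:Y}, the drift of $g_r(Y^{12})$ is then
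\[
D_{12}\eta_r-\frac{a_{12}+a_{21}}N|K_r|^2-K_r\cdot R^{12}\leq D_{12}\eta_r+|K_r||R^{12}| .
\]
Let $\sigma_\delta$ be the first time at which $|Y^{12}|\leq\delta$. By \eqref{eq:tree} and \eqref{eq:KR}, the expectation of $\one_{\{\kappa_{12}=0\}}g_r(Y^{12}_{\theta_{12}\wedge\sigma_\delta})$ is bounded uniformly in $\delta$. If $\kappa_{12}=0$ and particles $1$ and $2$ collide before $T$, this random variable tends to $+\infty$ as $\delta\to0$. By Fatou's lemma, this event has probability zero.

\textit{Step 2. No triple collision.} Suppose that particles $1,2,3$ collide at the same point before $T$. By Step 1, $\kappa_{12}>0$ and $\kappa_{13}>0$ a.s., so that $U^{12}U^{13}=1$ at time $\theta_{123}$. By Lemma \ref{lem:pairs} (ii), this has probability at most $Cr^{1/2}$ for every $r\in(0,1]$, hence probability zero. Exchangeability completes the proof. \hfill$\square$

\section{Convergence of the particle system}

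In this section we assume \eqref{eq:H1} and \eqref{eq:H2}. We fix $T>0$ and $M\geq1$, and work in setting (b). The notation $o(1)$ refers to the limit $N\to\infty$ with $r$ fixed. Constants may depend on the test function.

We first show that the collision rate can be read from the empirical measure at a small scale $r$ which does not depend on $N$.

\begin{prop}\label{prop:coll}
Let $\varphi\in C^2_b([0,T]\times\R^d\times\Sigma^2)$ and $r\in(0,1]$. Set
\[
\mathcal C_t:=\int_0^{t\wedge\tau}\iint\kappa_{\alpha\beta}\,\varphi(s,x,\alpha,\beta)\,\eta_r(x-y)\,\mu^N_s(dx,d\alpha)\mu^N_s(dy,d\beta)\,ds .
\]
Then
\[
\E\sup_{t\leq T}\Big|\int\one_{\{s\leq t\wedge\tau\}}\varphi\,d\nu^N-\mathcal C_t\Big|\leq Cr^{1/6}+o(1).
\]
\end{prop}

\textbf{Proof.} Put $\varphi^{ij}_t:=\varphi(t,X^i_t,\alpha_i,\alpha_j)$ and
\[
W_t:=\frac1N\sum_{i\neq j}\varphi^{ij}_{t\wedge\theta_{ij}}U^{ij}_{t\wedge\theta_{ij}} .
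\]
We compare $W_t$ first with $\mathcal C_t$, and then with the number of collisions.

\textit{Step 1.} We claim that
\begin{equation}\label{eq:W}
W_t=\mathcal C_t+\mathcal E_t,\qquad\text{with}\quad\E\sup_{t\leq T}|\mathcal E_t|\leq Cr^{1/2}+o(1).
\end{equation}
First, $\E|W_0|\leq Cr^{3/2}$. By \eqref{eq:U}, the drift of $\varphi^{ij}U^{ij}$ equals $N^{-1}\kappa_{ij}\varphi^{ij}\eta_r(Y^{ij})+e^{ij}$, where
\[
|e^{ij}|\leq C\Big(\frac1NU^{ij}\eta_r(Y^{ij})+|\nabla u_{ij}(Y^{ij})|(1+|R^{ij}|)+U^{ij}(1+|b^i|)\Big).
\]
The leading terms add up to $\mathcal C_t$, except for the diagonal $i=j$, which contributes $O(r^{-d}/N)$.

We now bound $N\E[\one_{\{t<\theta_{12}\}}|e^{12}_t|]$. The first term of $e^{12}$ contributes at most $Cr^{3/2-d}/N=o(1)$. The second one contributes at most $Cr^{1/2}+o(1)$, by \eqref{eq:u}, \eqref{eq:tree} and \eqref{eq:KR}. For the third one, \eqref{eq:u} gives
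\[
NU^{12}(1+|b^1|)\leq C(|K|\one_r)(Y^{12})+Cg_r(Y^{12})\Big(1+\frac1N\sum_{l\geq3}\one_{\{t<T_l\}}K^\flat(Y^{1l})\Big),
\]
and this contributes at most $Cr^{1/2}$ by \eqref{eq:tree}.

The martingale part of $W$ has the form $N^{-1}\sum_i\int_0^t\xi^i_s\cdot dB^i_s$, with
\[
|\xi^i_s|\leq C\sum_{j\neq i}\one_{\{s<\theta_{ij}\}}\big(|\nabla u_{ij}(Y^{ij}_s)|+U^{ij}_s\big).
\]
Expand the square of this sum. Each of the $N-1$ diagonal terms has a time integral with expectation at most $C_r/N$, by Lemma \ref{lem:pairs} (i) and $(U^{ij})^2\leq U^{ij}$. For each of the other terms the bound is $C/N^2$, by \eqref{eq:u} and \eqref{eq:tree}. Hence $\E\int_0^T|\xi^i_s|^2ds\leq C_r$. The $B^i$ being independent, the bracket of the martingale at time $T$ has expectation at most $C_r/N$. Doob's inequality then gives \eqref{eq:W}.

\textit{Step 2.} Let $t\leq T$. We sort the pairs $(i,j)$ in $W_t$ into three classes.

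The first class consists of the pairs which have collided with each other by time $t\wedge\tau$. For them $U^{ij}_{\theta_{ij}}=1$, by Theorem \ref{th:part}. Their contribution to $W_t$ is exactly $\int\one_{\{s\leq t\wedge\tau\}}\varphi\,d\nu^N$.

The second class consists of the other pairs with $T_{\{i,j\}}\leq t\wedge\tau$. At time $\theta_{ij}$, one of the two particles, say $i$, collides with a third particle $l$. Then $\theta_{ijl}=\theta_{ij}$, and $U^{il}=1$ at that time. The contribution of this class is therefore bounded, uniformly in $t$, by
\[
\frac CN\sum_{i,j,l\text{ distinct}}U^{ij}_{\theta_{ijl}}U^{il}_{\theta_{ijl}} .
\]
By Lemma \ref{lem:pairs} (ii), this has expectation at most $Cr^{1/2}$.

The third class consists of the pairs which are still present. It contributes at most $CS_t$, where
\[
S_t:=\frac1N\sum_{i\neq j}\one_{\{t\wedge\tau<T_{\{i,j\}}\}}U^{ij}_{t\wedge\tau}.
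\]

\textit{Step 3.} It remains to bound $\sup_{t\leq T}S_t$. By \eqref{eq:u} and \eqref{eq:tree},
\[
\E S_0+\E\int_0^{\tau\wedge T}S_s\,ds\leq Cr^{3/2}.
\]
We apply Step 1 with $\varphi=1$, in which case $W-S$ is nondecreasing. For $s\leq t\leq\tau\wedge T$, this gives
\[
S_t\leq S_s+C\int_s^t\Gamma_v\,dv+2\sup_{[0,T]}|\mathcal E|,\qquad\Gamma_v:=\one_{\{v<\tau\}}\int(\eta_r*\bar\mu^N_v)\,d\bar\mu^N_v .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:tree}, for $v<T$,
\[
\E\Gamma_v^2\leq\E\Big[\one_{\{v<\tau\}}\int(\eta_r*\bar\mu^N_v)^2d\bar\mu^N_v\Big]\leq\frac Cr+\frac{Cr^{-2d}}N .
\]
Let $h>0$. If $t\leq h$ we take $s=0$, and otherwise we average over $s\in(t-h,t)$. Since $S$ is constant after $\tau$, we get
\[
\sup_{t\leq T}S_t\leq S_0+\frac1h\int_0^{\tau\wedge T}S_s\,ds+Ch^{1/2}\|\Gamma\|_{L^2(0,T)}+2\sup_{[0,T]}|\mathcal E| .
\]
With $h=r^{4/3}$, the expectation of the right-hand side is at most $Cr^{1/6}+o(1)$. The proposition follows from the three steps. \hfill$\square$
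\medskip

For $\mu\in\mathbf M$ and $\varphi\in C^2_c(\X)$, we define
\begin{align*}
\mathcal G_r(\mu,\varphi):={}&\int D_\alpha\Delta\varphi\,d\mu+\iint\Big[a_{\alpha\beta}(K*\eta_r)(x-y)\cdot\nabla\varphi(x,\alpha)\\
&\qquad\qquad\qquad\qquad-\kappa_{\alpha\beta}\eta_r(x-y)\varphi(x,\alpha)\Big]\mu(dx,d\alpha)\mu(dy,d\beta).
\end{align*}
This is a bounded continuous function of $\mu$.

\begin{lemma}\label{lem:tight}
(i) For $\varphi\in C^2_c(\X)$ and $r\in(0,1]$,
\begin{equation}\label{eq:approx}
\E\sup_{t\leq T}\Big|\langle\mu^N_{t\wedge\tau}-\mu^N_0,\varphi\rangle-\int_0^{t\wedge\tau}\mathcal G_r(\mu^N_s,\varphi)\,ds\Big|\leq Cr^{1/6}+o(1).
\end{equation}
(ii) The processes $(\mu^N_{t\wedge\tau})_{t\leq T}$ are tight in the Skorokhod space $D([0,T],\mathbf M)$, and their limit points have continuous paths.
\end{lemma}

\textbf{Proof.} (i) By Theorem \ref{th:part}, each removed particle has exactly one partner. Therefore
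\[
\langle\mu^N_{t\wedge\tau},\varphi\rangle=\frac1N\sum_i\varphi(Z^i_{t\wedge\tau\wedge T_i})-\int\one_{\{s\leq t\wedge\tau\}}\varphi(x,\alpha)\,d\nu^N .
\]
We apply It\^o's formula to the first term. Its martingale part has a bracket of order $1/N$. Replacing $K$ by $K*\eta_r$ in the drift creates an error with expectation at most $C\|K_r\|_p\leq Cr^{1/2}$, by \eqref{eq:tree}. No diagonal term appears, since $K*\eta_r(0)=0$. The second term is handled by Proposition \ref{prop:coll}.

(ii) The time integral in \eqref{eq:approx} is Lipschitz in $t$, with a constant which depends only on $r$ and $\varphi$. Since $r$ is arbitrary, for every $\gamma>0$ we have
\[
\lim_{h\to0}\limsup_N\PP\Big(\sup_{|t-s|\leq h}|\langle\mu^N_{t\wedge\tau}-\mu^N_{s\wedge\tau},\varphi\rangle|>\gamma\Big)=0 .
\]
So the real processes $\langle\mu^N_{\cdot\wedge\tau},\varphi\rangle$ are tight, with continuous limits.

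Next, \eqref{eq:drift} gives $\E\sup_{t\leq\theta_{\{1\}}}|X^1_t-X^1_0|\leq C$. Together with \eqref{eq:H1}, this shows that $\E\sup_{t\leq T}\bar\mu^N_{t\wedge\tau}(|x|>R)\to0$ as $R\to\infty$, uniformly in $N$. Hence the paths stay in a compact subset of $\mathbf M$ with probability arbitrarily close to one, uniformly in $N$.

By Jakubowski's criterion \cite[Theorem 3.1]{Jak}, tightness follows from this compact containment and from the tightness of the images under a family of continuous real functions which separates points and is closed under addition. The functions $\langle\cdot,\varphi\rangle$ form such a family. \hfill$\square$

\begin{prop}\label{prop:limit}
Let $(\mu,\vartheta)$ be a limit in law of a subsequence of $(\mu^N_{\cdot\wedge\tau},\tau\wedge T)$. Then a.s.\ $\mu_0=\rho_0$, the path $\mu$ is constant on $[\vartheta,T]$, and it is a weak solution of \eqref{eq:PDE} on $[0,\vartheta]$.
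\end{prop}

\textbf{Proof.} By Skorokhod's representation theorem and the continuity of $\mu$, we may assume that the convergence holds a.s.\ and uniformly in time. The first two assertions are then clear.

\textit{Step 1. Integrability.} Let $\psi\in C_c(\X)$ be nonnegative, $t<T$ and $k\geq1$. We expand $\langle\mu^N_t,\psi\rangle^k$. The terms with a repeated label contribute $O(1/N)$. By Fatou's lemma, Lemma \ref{lem:norm} (i) and Proposition \ref{prop:Lq} (ii),
\[
\E[\one_{\{t<\vartheta\}}\langle\mu_t,\psi\rangle^k]\leq\limsup_N\int\psi^{\otimes k}dF_k(t)\leq(A\|\psi\|_p)^k .
\]
Letting $k\to\infty$ shows that $\langle\mu_t,\psi\rangle\leq A\|\psi\|_p$ a.s.\ on $\{t<\vartheta\}$. We use this for rational $t$ and a countable dense family of functions $\psi$. By continuity in time, we conclude that a.s.\ on $\{\vartheta>0\}$, $\|\mu_t\|_q\leq A$ for all $t\leq\vartheta$.

\textit{Step 2. The equation.} Passing to the limit in \eqref{eq:approx} gives
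\[
\E\sup_{t\leq\vartheta}\Big|\langle\mu_t-\rho_0,\varphi\rangle-\int_0^t\mathcal G_r(\mu_s,\varphi)\,ds\Big|\leq Cr^{1/6}.
\]
By Step 1, for $s<\vartheta$ the densities $\eta_r*\mu_s$ are bounded in $L^1\cap L^q$, and they converge to $\mu_s$ in this space as $r\to0$. Since $q\geq2$, this and Lemma \ref{lem:kernel} (iii) show that $\mathcal G_r(\mu_s,\varphi)$ is uniformly bounded and tends to $\mathcal G(\mu_s,\varphi)$. So the weak formulation holds a.s.\ for each $\varphi$. By density of a countable family, it holds a.s.\ for all $\varphi\in C^2_c(\X)$. \hfill$\square$

\section{Well-posedness of the limit equation and propagation of chaos}

\textbf{Proof of Theorem \ref{th:PDE}.} Let $P^\alpha_t:=e^{tD_\alpha\Delta}$. Testing the equation against the backward heat flow shows that a weak solution satisfies
\begin{equation}\label{eq:mild}
\rho^\alpha_t=P^\alpha_t\rho^\alpha_0-\int_0^t\Big(\dv P^\alpha_{t-s}(\rho^\alpha_sE^\alpha_s)+P^\alpha_{t-s}\sum_\beta\kappa_{\alpha\beta}\rho^\alpha_s\rho^\beta_s\Big)ds .
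\end{equation}

\textit{Step 1. Uniqueness.} Consider two weak solutions on $[0,T]$ with the same initial value, and let $\delta(t)$ be the norm of their difference in $L^1\cap L^q$. By Lemma \ref{lem:kernel} (iii), the fields $E^\alpha$ are bounded, and they differ by at most $C\delta(t)$ in $L^\infty$. So the terms $\rho^\alpha E^\alpha$ differ by at most $C\delta(t)$ in $L^1\cap L^q$. The products $\rho^\alpha\rho^\beta$ differ by at most $C\delta(t)$ in $L^1\cap L^{q/2}$.

The operator $\nabla P^\alpha_t$ has norm at most $Ct^{-1/2}$ on $L^1$ and on $L^q$. The operator $P^\alpha_t$ maps $L^{q/2}$ to $L^q$ with norm at most $Ct^{-d/(2q)}=Ct^{-1/4}$. Hence \eqref{eq:mild} gives
\[
\delta(t)\leq C\int_0^t(t-s)^{-1/2}\delta(s)\,ds .
\]
Since $\delta$ is bounded, iterating this inequality shows that $\delta\equiv0$.

\textit{Step 2. Existence.} Similar estimates show that the right-hand side of \eqref{eq:mild} is a contraction on a ball of $L^\infty(0,T_0;L^1\cap L^\infty)$, where $T_0>0$ depends only on upper bounds for $\|\rho_0\|_1$ and $\|\rho_0\|_\infty$. The fixed point is continuous in time with values in $L^1$. It belongs to $L^2(0,T_0;H^1)$, because $\rho^\alpha E^\alpha$ and $\rho^\alpha\rho^\beta$ are bounded in $L^2$. Since $\dv E^\alpha=\sum_\beta a_{\alpha\beta}\rho^\beta$, it solves
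\[
\partial_t\rho^\alpha+E^\alpha\cdot\nabla\rho^\alpha-D_\alpha\Delta\rho^\alpha=-\rho^\alpha\sum_\beta(a_{\alpha\beta}+\kappa_{\alpha\beta})\rho^\beta .
\]
We view this as a linear equation with bounded coefficients. Testing it against the negative part of $\rho^\alpha$ and using Gr\"onwall's lemma gives $\rho^\alpha\geq0$.

By \eqref{eq:coef}, $a_{\alpha\beta}+\kappa_{\alpha\beta}$ equals $m_\alpha c_{\alpha\beta}$ if $c_{\alpha\beta}\geq0$, and $m_\beta|c_{\alpha\beta}|$ otherwise. So the right-hand side is nonpositive. Testing against $(\rho^\alpha-\|\rho_0\|_\infty)_+$ then gives $\rho^\alpha\leq\|\rho_0\|_\infty$. Finally, the mass is nonincreasing by \eqref{eq:mild}. We can therefore repeat the construction on successive intervals of length $T_0$. \hfill$\square$
\medskip

\textbf{Proof of Theorem \ref{th:chaos} (i) and (ii).} We apply the results of Section 4 with
\[
M:=|\Sigma|\,\|\rho_0\|_\infty+1 .
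\]
By Lemma \ref{lem:tight}, the pairs $(\mu^N_{\cdot\wedge\tau},\tau\wedge T)$ are tight. Let $(\mu,\vartheta)$ be a limit point. Proposition \ref{prop:limit} and the uniqueness in Theorem \ref{th:PDE} show that $\mu_t=\rho_{t\wedge\vartheta}$ for all $t\leq T$, a.s. In particular $\|\eta_\eps*\bar\mu_T\|_\infty\leq M-1$.

On the event $\{\tau\leq T\}$, we have $\|\eta_\eps*\bar\mu^N_{T\wedge\tau}\|_\infty\geq M$. The map $\mu\mapsto\|\eta_\eps*\bar\mu\|_\infty$ is continuous on $\mathbf M$, and $\eps$ does not depend on $N$. Since the limit point was arbitrary, it follows that
\begin{equation}\label{eq:tauT}
\lim_N\PP(\tau\leq T)=0 .
\end{equation}
Hence $\vartheta=T$ and $\mu=\rho$ for every limit point, which proves (i).

For (ii), let $\varphi$ be as in Proposition \ref{prop:coll}. By (i) and \eqref{eq:tauT}, $\mathcal C_T$ converges in $L^1(\PP)$ to
\[
\sum_{\alpha,\beta}\kappa_{\alpha\beta}\int_0^T\int_{\R^d}\varphi(t,x,\alpha,\beta)\,\rho^\alpha_t\,(\eta_r*\rho^\beta_t)\,dx\,dt .
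\]
We now use Proposition \ref{prop:coll} and \eqref{eq:tauT}, and let $r\to0$. This shows that $\int\one_{\{s\leq T\}}\varphi\,d\nu^N$ converges in probability to the same expression with $\rho^\beta_t$ in place of $\eta_r*\rho^\beta_t$. A countable family of such test functions determines weak convergence, and (ii) follows. \hfill$\square$

\section{Strong chaos}

It remains to improve weak convergence to convergence in total variation, which we do using the smoothing effect of the noise.
\medskip

\textbf{Proof of Theorem \ref{th:chaos} (iii).} Fix $k\geq1$ and $0<t<T$, and keep the stopping time $\tau$ of Section 5. By \eqref{eq:tauT}, it suffices to prove that $F_k(t)\to\rho_t^{\otimes k}$ in $L^1(\X^k)$. By (i) and exchangeability, we already know that $F_k(v)\to\rho_v^{\otimes k}$ weakly for every $v\leq T$.

Let $P_s:=\exp(s\sum_{i\leq k}D_i\Delta_i)$, $\theta:=T_{\{1,\dots,k\}}\wedge\tau$ and $s\in(0,t)$. Take $\psi\in C_c^\infty(\X^k)$ with $|\psi|\leq1$. We apply It\^o's formula to $P_{t-v}\psi(Z^1_v,\dots,Z^k_v)$ for $v\in[t-s,t\wedge\theta]$, on the event $\{t-s<\theta\}$. Using $|\nabla P_v\psi|\leq C_kv^{-1/2}$ and \eqref{eq:drift}, and taking the supremum over $\psi$, we obtain
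\[
\|F_k(t)-P_sF_k(t-s)\|_1\leq C_k\sqrt s+\PP(t-s<\theta\leq t).
\]
The last term is the difference between the masses of $F_k(t-s)$ and $F_k(t)$. It tends to $\|\rho_{t-s}\|_1^k-\|\rho_t\|_1^k$, which is at most $C_ks$.

For fixed $s$, the densities $P_sF_k(t-s)$ converge pointwise to $P_s\rho_{t-s}^{\otimes k}$, and their masses converge too. By Scheff\'e's lemma they converge in $L^1$. Finally, \eqref{eq:mild} started at time $t-s$ gives $\|\rho_t^{\otimes k}-P_s\rho_{t-s}^{\otimes k}\|_1\leq C_k\sqrt s$. Altogether,
\[
\limsup_N\|F_k(t)-\rho_t^{\otimes k}\|_1\leq C_k\sqrt s ,
\]
and we conclude by letting $s\to0$. \hfill$\square$

\end{document}
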